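\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{clm}{Claim}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\hrho}{\hat{\rho}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fD}{\mathbf{D}}
\newcommand{\fI}{\mathbf{I}}
\newcommand{\fL}{\mathbf{L}}
\newcommand{\fM}{\mathbf{M}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dif}{\,\mathrm{d}}
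\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title[Frequency locking for arbitrary tuples of matrices]{Frequency locking of Lyapunov maximizing measures for arbitrary tuples of matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Take any finite tuple of real or complex square matrices with positive joint spectral radius, and multiply each matrix by a positive weight. We prove that, outside a closed set of weights of Hausdorff codimension at least one, the Lyapunov maximizing measures use the matrices with rational and locally constant frequencies. This was known for certain pairs of $2\times2$ matrices with Sturmian maximizing measures. We deduce that in every dimension the optimal frequencies are rational for almost every tuple and locally constant on an open dense set. For irreducible tuples with a simple top exponent, we show that locking under changes of the weights implies locking under all small perturbations.
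\end{abstract}

\maketitle

\section{Introduction}

Let $\bK$ be $\bR$ or $\bC$, and fix integers $d\ge1$ and $k\ge2$. Write $\fM=M_d(\bK)^k$, and let $N$ be the real dimension of $\fM$. The {\bf joint spectral radius} of $\bA=(A_1,\dots,A_k)\in\fM$ is
\[
\hrho(\bA):=\lim_{n\to\infty}\ \max_{i_1,\dots,i_n}\|A_{i_n}\cdots A_{i_1}\|^{1/n}.
\]
It is continuous in $\bA$ \cite{HS95}, and we put $\fM_+:=\{\bA\in\fM:\hrho(\bA)>0\}$. A product of length $n$ with spectral radius $\hrho(\bA)^n$ is a {\bf spectrum maximizing product}. Lagarias and Wang \cite{LW95} conjectured that every tuple has one. This is false \cite{BM02}. Maesumi \cite[Conjecture~8]{Mae08} conjectured that it is true for Lebesgue almost every tuple, and the counter-examples are also expected to be nowhere dense \cite{BL24}.

These questions have an ergodic formulation. Let $\cM$ be the set of Borel probability measures on $\Sigma=\{1,\dots,k\}^\bN$ that are invariant under the shift $\sigma$. The {\bf Lyapunov exponent} and the {\bf frequency vector} of $\mu\in\cM$ are
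\[
\chi(\bA,\mu):=\lim_{n\to\infty}\frac1n\int\log\|A_{\omega_n}\cdots A_{\omega_1}\|\dif\mu(\omega),
\qquad
f(\mu):=\big(\mu\{\omega_1=i\}\big)_{i=1}^k .
\]
The maximum of $\chi(\bA,\cdot)$ over $\cM$ exists and equals $\log\hrho(\bA)$; see \cite[\S~3]{Mor10}. A measure attaining it is a ({\bf Lyapunov}) {\bf maximizing measure}. A spectrum maximizing product exists exactly when some maximizing measure is periodic, and the frequency vector of such a measure is rational.

Bousch and Mairesse \cite{BM02} found their counter-examples by making the frequencies irrational. They considered families $(A,tB)$ of pairs of $2\times 2$ matrices whose maximizing measure is Sturmian, with a slope that varies continuously with $t$. The constructions in \cite{BTV03,Koz05,HMST11,JP18} use families of the same form. Morris and Sidorov \cite[Theorem~2.3]{MS13} proved, for non-negative pairs satisfying a Sturmian hypothesis, that the slope is a devil's staircase which is irrational only on a set of Hausdorff dimension zero. A special case had been asserted in \cite{BM02}. Gao \cite{Gao25} proved that every balanced pair has a unique maximizing measure and that it is Sturmian, and deduced that the theorem of Morris and Sidorov holds for all balanced pairs.

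In these results on the staircase, the maximizing measures are identified first and their frequencies are studied afterwards. No such identification is available for general tuples. We show that it is not needed. For $t\in\bR^k$ and $\bA\in\fM_+$, set
\[
\bA(t):=(e^{t_1}A_1,\dots,e^{t_k}A_k),\qquad P_\bA(t):=\log\hrho(\bA(t)).
\]

\begin{defn}\label{defn:locked}
A tuple $\bA\in\fM_+$ is {\bf locked} if $P_\bA$ is affine near $0$. Its gradient there is denoted by $\alpha(\bA)$. The tuple is {\bf stably locked} if all tuples in a neighborhood of $\bA$ in $\fM$ are locked, with the same value of $\alpha$.
\end{defn}

\begin{rmk}
By Lemma~\ref{lem:subgradient}, $\bA$ is locked iff all maximizing measures of all the tuples $\bA(t)$ with $t$ small have the same frequency vector. That vector is then $\alpha(\bA)$.
\end{rmk}

Our first theorem holds for every tuple. It assumes no invertibility, irreducibility, positivity or domination.

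\begin{thm}\label{thm:main}
Let $\bA\in\fM_+$.
\begin{itemize}
\item[(i)] If $\bA$ is locked, then $\alpha(\bA)\in\bQ^k$.
\item[(ii)] The set of $t\in\bR^k$ for which $\bA(t)$ is not locked is closed and has Hausdorff dimension at most $k-1$.
\item[(iii)] If $k=2$, the set of $s\in\bR$ for which $(A_1,e^sA_2)$ is not locked is closed and has Hausdorff dimension zero.
\end{itemize}
\end{thm}

Thus, whatever the pair and the dimension, the mechanism of Bousch and Mairesse can only act on a set of parameters of dimension zero. In the second theorem all the matrix entries vary.

\begin{thm}\label{thm:typical}
The following hold for all $d\ge1$ and $k\ge2$.
\begin{itemize}
\item[(i)] Outside a subset of $\fM$ of Hausdorff dimension at most $N-1$, all maximizing measures of a tuple have the same frequency vector, and this vector is rational.
\item[(ii)] Lebesgue almost every tuple is locked, and the stably locked tuples form an open dense subset of $\fM$.
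\end{itemize}
\end{thm}

Let $\fI$ be the set of tuples in $\fM_+$ that are {\bf irreducible}, by which we mean that their products, together with the identity, span $M_d(\bK)$. This is an open set of full measure. Let $\wedge^2\bA$ be the tuple of second exterior powers, and consider the open set
\[
\fD:=\{\bA\in\fM:\hrho(\wedge^2\bA)<\hrho(\bA)^2\}.
\]
It consists of the tuples whose maximizing measures all have a simple top exponent. By Birkhoff's contraction theorem it contains all tuples of positive matrices. For $d=2$ it contains every tuple in which no single matrix is spectrum maximizing.

\begin{thm}\label{thm:stable}
Every locked tuple in $\fD\cap\fI$ is stably locked. Consequently, the stably locked tuples in $\fD$ form an open subset of full measure in $\fD$.
\end{thm}

The dimension bounds in Theorems~\ref{thm:main} and~\ref{thm:typical} are attained, and $\fD$ cannot be omitted from the first assertion of Theorem~\ref{thm:stable}. We do not prove Maesumi's conjecture. We prove what it predicts about frequencies, and rational frequencies alone do not force periodicity. They do force it in some classes of tuples, and one such class is treated in Proposition~\ref{prop:separated}.

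Standard facts are collected in \S~\ref{se:pre}. In \S~\ref{se:Morris} we combine an approximation theorem of Morris \cite{Mor10} with convexity, to show that an irrational frequency forces $P_\bA$ to bend sharply at arbitrarily small scales. The three theorems are proved in \S~\ref{se:main}, where Theorem~\ref{thm:stable} requires a separate argument based on entropy. Consequences and examples are discussed in \S~\ref{se:FD}, and Proposition~\ref{prop:separated} is proved in Appendix~\ref{se:app}.

\section{Preliminaries}\label{se:pre}

\subsection{Words and frequencies}

For a word $w=i_1\cdots i_n$ over $\{1,\dots,k\}$, write $|w|=n$ and $[w]_\bA=A_{i_n}\cdots A_{i_1}$. The empty word gives the identity matrix. A {\bf factor} of $w$ is a block of consecutive letters of $w$. Let $|w|_i$ count the occurrences of $i$ in $w$, and for $n\ge1$ put $f(w)=(|w|_i/n)_{i=1}^k$. For $\omega\in\Sigma$ write $\omega|_n=\omega_1\cdots\omega_n$. The Euclidean norm and its operator norm are denoted by $\|\cdot\|$, and the spectral radius by $\rho$.

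Let $\bA\in\fM_+$. Multiplying the matrices by weights adds $\ip{t}{f(\mu)}$ to the exponent of $\mu$, so
\begin{equation}\label{eq:variational}
P_\bA(t)=\max_{\mu\in\cM}\big(\chi(\bA,\mu)+\ip{t}{f(\mu)}\big).
\end{equation}
Hence $P_\bA$ is convex and Lipschitz. Periodic measures give, for every non-empty word $w$,
\begin{equation}\label{eq:periodic}
P_\bA(t)\ge\frac{\log\rho([w]_\bA)}{|w|}+\ip{t}{f(w)},\qquad\forall t\in\bR^k.
\end{equation}

\begin{lem}\label{lem:subgradient}
Let $\bA\in\fM_+$ and $\alpha\in\bR^k$.
\begin{itemize}
\item[(i)] If $\mu$ is maximizing for $\bA(t)$, then $f(\mu)$ is a subgradient of $P_\bA$ at $t$.
\item[(ii)] The set $C_\alpha$ of points at which $\alpha$ is a subgradient of $P_\bA$ is closed and convex, and $P_\bA-\ip{\cdot}{\alpha}$ is constant on it.
\end{itemize}
\end{lem}

\begin{proof}
Assertion (i) follows from \eqref{eq:variational}. For (ii), note that $C_\alpha$ is the set of minimizers of the convex function $P_\bA-\ip{\cdot}{\alpha}$.
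\end{proof}

\subsection{Extremal norms}

The set $\fI$ is open and invariant under the maps $\bA\mapsto\bA(t)$. Its complement lies in a proper real algebraic subset of $\fM$. Indeed, a diagonal matrix with distinct entries and the all-ones matrix generate $M_d(\bK)$, and $\det A_1\ne0$ implies $\hrho(\bA)>0$.

A norm $|\cdot|$ on $\bK^d$ is {\bf extremal} for $\bA$ if $|A_iv|\le\hrho(\bA)|v|$ for all $i$ and $v$. The next two lemmas are known (see \cite{Wir02} and \cite[\S~3]{Mor10}), and we include their short proofs.

\begin{lem}\label{lem:extremal}
Every $\bA\in\fI$ has a neighborhood $\cU$ and a constant $C$ such that each $\bB\in\cU$ has an extremal norm satisfying $\|v\|\le|v|\le C\|v\|$. Moreover, $\log\hrho$ is locally Lipschitz on $\fI$.
\end{lem}

\begin{proof}
Choose words $u_1,\dots,u_{d^2}$ such that the matrices $[u_j]_\bA$ form a basis of $M_d(\bK)$. Write $\bB'=\bB/\hrho(\bB)$. There is $C_0$ such that, for all $\bB$ near $\bA$ and all matrices $X$,
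\[
\|X\|\le C_0\max_j|\tr([u_j]_{\bB'}X)|.
\]
Every product of $\bB'$ has spectral radius at most $1$, so its trace has modulus at most $d$. Hence $\|[w]_{\bB'}\|\le C:=dC_0$ for all $w$. The norm $|v|=\sup_w\|[w]_{\bB'}v\|$ has the required properties. Using this norm, for any other tuple $\tilde\bB$ we get
\[
\hrho(\tilde\bB)\le\max_i|\tilde B_i|\le\hrho(\bB)+C\max_i\|\tilde B_i-B_i\|,
\]
and the last assertion follows.
\end{proof}

\begin{lem}\label{lem:calibrated}
Suppose that $\hrho(\bA)=1$, that $|\cdot|$ is extremal for $\bA$, and that $\mu$ is maximizing. For every $\omega\in\supp\mu$ there is $v\in\bK^d$ with $|[\omega|_n]_\bA v|=1$ for all $n\ge0$.
\end{lem}

\begin{proof}
By sub-additivity, $0=\chi(\bA,\mu)\le\frac1n\int\log|[\omega|_n]_\bA|\dif\mu$. The integrand is non-positive and constant on cylinders of length $n$, so it vanishes on $\supp\mu$. Thus for $\omega\in\supp\mu$ the sets $\{v:|v|=|[\omega|_n]_\bA v|=1\}$ are non-empty. They are compact and decrease with $n$, so they have a common point.
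\end{proof}

\section{A theorem of Morris revisited}\label{se:Morris}

The one substantial result that we import is the following \cite[Theorem~1.2]{Mor10}. Its proof relies on the work of Bressaud and Quas \cite{BQ07} on periodic approximation of sub-shifts.

\begin{thm}[Morris]\label{thm:Morris}
For every $\bA\in\fM$ and every $r\in\bN$,
\[
\hrho(\bA)-\max_{1\le|w|\le n}\rho([w]_\bA)^{1/|w|}=O(n^{-r})\qquad\text{as } n\to\infty.
\]
\end{thm}

We shall need no uniformity in $\bA$. What matters is that the estimate holds for all large $n$, and not only along a subsequence.

For a convex function $F:\bR\to\bR$ and $\delta>0$, put
\[
\Delta_F(s,\delta)=F(s+\delta)+F(s-\delta)-2F(s).
\]
This quantity is non-negative and non-decreasing in $\delta$. Call $s$ a {\bf regular point} of $F$ if there is $\ve>0$ such that $\Delta_F(s,\delta)\le\delta^{1+\ve}$ for all sufficiently small $\delta$. At a regular point $F$ is differentiable.

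Call $\vp\in\bR^k$ {\bf Diophantine} if there is $\tau>0$ such that $|\ip{\vp}{m}|\ge(2+\max_i|m_i|)^{-\tau}$ for all $m\in\bZ^k$ with $\ip{\vp}{m}\ne0$. Integer vectors are Diophantine, and they suffice for the main theorems.

\begin{prop}\label{prop:rational}
Let $\bA\in\fM_+$, let $\vp$ be Diophantine, and let $F(s)=P_\bA(s\vp)$. If $s$ is a regular point of $F$, then $F'(s)=\ip{\vp}{f(w)}$ for some word $w$.
\end{prop}

\begin{proof}
Replacing $\bA$ by $\bA(s\vp)$, we may take $s=0$. Let $\ve\in(0,1)$ be as in the definition of regularity.

If $w,w'$ are non-empty words of length at most $n$, then $|w||w'|(f(w)-f(w'))$ is an integer vector with entries of modulus at most $n^2$. Hence there is $\kappa>0$ such that, for $n\ge2$ and all such words,
\begin{equation}\label{eq:gap}
\ip{\vp}{f(w)}\ne\ip{\vp}{f(w')}\quad\Longrightarrow\quad|\ip{\vp}{f(w)}-\ip{\vp}{f(w')}|\ge n^{-\kappa}.
\end{equation}

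Fix an integer $r>\kappa/\ve$. Since $\hrho(\bA)>0$, Theorem~\ref{thm:Morris} with exponent $2r+1$ gives, for every large $n$, a word $w_n$ of length at most $n$ with
\[
\frac{\log\rho([w_n]_\bA)}{|w_n|}\ge F(0)-n^{-2r}.
\]
Put $a_n=\ip{\vp}{f(w_n)}$. By \eqref{eq:periodic},
\begin{equation}\label{eq:support}
F(s)\ge F(0)+a_ns-n^{-2r},\qquad\forall s\in\bR.
\end{equation}
Use \eqref{eq:support} at $s=\delta$ with the larger of $a_n,a_{n+1}$, and at $s=-\delta$ with the smaller. Adding the two inequalities gives
\[
\Delta_F(0,\delta)\ge\delta|a_n-a_{n+1}|-2n^{-2r}.
\]
Taking $\delta=n^{-r}$, we obtain for all large $n$
\[
|a_n-a_{n+1}|\le n^{-r\ve}+2n^{-r}<(n+1)^{-\kappa}.
\]
By \eqref{eq:gap}, the sequence $a_n$ is eventually equal to a constant $a$. Letting $n\to\infty$ in \eqref{eq:support} shows that $a$ is a subgradient of $F$ at $0$. Therefore $F'(0)=a$.
\end{proof}

The comparison of consecutive approximants is the classical argument by which an irrational number cannot be too well approximated at every scale. It remains to see that non-regular points are rare.

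\begin{lem}\label{lem:dimension}
Let $V\subset\bR^m$ be open, where $m\ge0$. Let $G:V\times\bR\to\bR$ be locally Lipschitz, and convex in the last variable. Then the set
\[
Z=\{(x,s):s\text{ is not a regular point of }G(x,\cdot)\}
\]
has Hausdorff dimension at most $m$.
\end{lem}

\begin{proof}
It suffices to treat $Z\cap(Q\times[-R,R])$, for a compact cube $Q\subset V$ and $R>0$. Let $L\ge1$ be a Lipschitz constant of $G$ on $Q\times[-R-2,R+2]$, and fix $\ve\in(0,1)$. For $\delta=2^{-j}$ with $j\ge1$, put
\[
Z_j=\{(x,s)\in Q\times[-R,R]:\Delta_{G(x,\cdot)}(s,\delta)\ge2\delta^{1+\ve}\}.
\]
At a non-regular point, the defining inequality with exponent $1+\ve/2$ fails at arbitrarily small scales. Since $\Delta$ is monotone in the scale, every point of $Z\cap(Q\times[-R,R])$ lies in infinitely many $Z_j$.

Cover $Q$ by $O(\delta^{-m(1+\ve)})$ subcubes of diameter at most $\delta^{1+\ve}/(4L)$. Fix one of them, choose a point $x_0$ in it, and let $g=G(x_0,\cdot)$. If $(x,s)\in Z_j$ and $x$ is in this subcube, then $\Delta_g(s,\delta)\ge\delta^{1+\ve}$. So the right derivative of $g$ increases by at least $\delta^\ve$ between $s-\delta$ and $s+\delta$. Its total increase on $[-R-1,R+1]$ is at most $2L$. Hence a $2\delta$-separated set of such values $s$ has at most $2L\delta^{-\ve}$ elements.

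It follows that $Z_j$ is covered by $O(\delta^{-m-(m+1)\ve})$ sets of diameter $O(\delta)$. Summing over $j\ge j_0$ and letting $j_0\to\infty$, we see that $\limsup_jZ_j$ has dimension at most $m+(m+1)\ve$. Now let $\ve\to0$.
\end{proof}

\section{Proof of the main theorems}\label{se:main}

\subsection{Varying the weights}

We begin with a statement along lines.

\begin{prop}\label{prop:line}
Let $\bA\in\fM_+$, let $\vp$ be Diophantine, and let $F(s)=P_\bA(s\vp)$. The set of points near which $F$ is not affine is closed and has Hausdorff dimension zero.
\end{prop}

\begin{proof}
The set is closed by definition. For each word $w$, the points at which $\ip{\vp}{f(w)}$ is a subgradient of $F$ form an interval, possibly empty or degenerate, on which $F$ is affine. By Proposition~\ref{prop:rational}, these countably many intervals cover all regular points. So the set in question consists of non-regular points and of endpoints of these intervals. Apply Lemma~\ref{lem:dimension} with $m=0$.
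\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $e_1,\dots,e_k$ be the standard basis of $\bR^k$.

(i). The function $s\mapsto P_\bA(se_i)$ is affine near $0$, so $0$ is a regular point. Its slope is rational by Proposition~\ref{prop:rational}.

(ii). The tuple $\bA(t)$ is locked iff $P_\bA$ is affine near $t$, which is an open condition on $t$. Apply Lemma~\ref{lem:dimension} to $P_\bA$, with each $t_i$ in turn as the last variable. By Proposition~\ref{prop:rational}, for $t$ outside a set of dimension at most $k-1$, all partial derivatives of $P_\bA$ exist at $t$ and are rational. The subgradient of $P_\bA$ at such a point is the vector of partial derivatives, so $t\in C_\alpha$ for some $\alpha\in\bQ^k$. If $t$ is an interior point of $C_\alpha$, then $\bA(t)$ is locked by Lemma~\ref{lem:subgradient}~(ii). The remaining points lie on the boundaries of countably many convex sets, and each such boundary has dimension at most $k-1$.

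(iii). We have $P_\bA(t_1,t_2)=t_1+P_\bA((t_2-t_1)e_2)$, so this is Proposition~\ref{prop:line} with $\vp=e_2$.
\end{proof}

\subsection{Varying the matrices}

\begin{proof}[Proof of Theorem~\ref{thm:typical}]
(i). After discarding a proper algebraic subset, we may restrict to tuples in $\fI$ all of whose matrices are non-zero. Fix $i$, and write $A_i=e^sS$ with $S$ on the Hilbert--Schmidt unit sphere. This gives smooth charts $(x,s)\in V\times\bR$ with $V\subset\bR^{N-1}$, where $x$ records $S$ and the other matrices. In these charts $\log\hrho$ is convex in $s$, and it is locally Lipschitz by Lemma~\ref{lem:extremal}. By Lemma~\ref{lem:dimension} and Proposition~\ref{prop:rational}, the derivative $\partial_iP_\bA(0)$ exists and is rational for all $\bA$ outside a set of dimension at most $N-1$. By Lemma~\ref{lem:subgradient}~(i), it equals the $i$-th entry of $f(\mu)$ for every maximizing measure $\mu$. Take the union of the exceptional sets over $i$.

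(ii). For $\alpha\in\bQ^k$ and $n\in\bN$, let
\[
\fL_{\alpha,n}=\{\bA\in\fM_+:P_\bA(t)=P_\bA(0)+\ip{t}{\alpha}\text{ whenever }\|t\|\le1/n\}.
\]
These sets are relatively closed in $\fM_+$. By Theorem~\ref{thm:main}~(i), their union $\fL$ is the set of locked tuples.

By Theorem~\ref{thm:main}~(ii), for each fixed $\bA\in\fM_+$ the set $\{t:\bA(t)\notin\fL\}$ is null. By Fubini's theorem, there is $t$ for which $\{\bA\in\fM_+:\bA(t)\notin\fL\}$ is null. The map $\bA\mapsto\bA(t)$ is a linear automorphism of $\fM$ preserving $\fM_+$, and $\fM\setminus\fM_+$ is null. So $\fL$ has full measure.

The stably locked tuples form an open set, which contains the interior of each $\fL_{\alpha,n}$. Suppose that it misses a non-empty open set $\cU\subset\fM_+$. Then each $\cU\cap\fL_{\alpha,n}$ is nowhere dense, so $\cU\cap\fL$ is meager. By Theorem~\ref{thm:main}~(ii), for every $\bA\in\cU$ there is $t\in\bQ^k$ with $\bA(t)\in\cU\cap\fL$. Thus countably many images of $\cU\cap\fL$ under linear automorphisms cover $\cU$, contradicting Baire's theorem.
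\end{proof}

\subsection{Stability}

To prove Theorem~\ref{thm:stable}, we compare extremal norms for two different weights. The logarithm of their ratio gives a function with values in $\bR/\bZ$. If locking were unstable, this function would take each value constantly along some extremal orbit, and a word of length $n$ would determine the value to exponential precision. The next lemma shows that a finite alphabet does not allow this.

The function we use is analogous to the difference of two weak KAM solutions. In Lagrangian dynamics, Massart \cite{Mas09} studied such circle-valued functions, and Bernard \cite{Ber10} related the quotient Aubry set to semi-continuity under perturbation.

\begin{lem}\label{lem:entropy}
Let $C>0$ and $\theta\in(0,1)$. There is no family $(\cW_c)_{c\in\bR/\bZ}$ of sets of words over $\{1,\dots,k\}$ with both of the following properties.
\begin{itemize}
\item[(i)] Each $\cW_c$ is closed under taking factors and contains words of every length.
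\item[(ii)] If $w\in\cW_c\cap\cW_{c'}$, then $\operatorname{dist}(c,c')\le C\theta^{|w|}$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose that such a family exists. For an arc $J\subset\bR/\bZ$ of positive length, let $p_J(n)$ be the number of words of length $n$ in $\bigcup_{c\in J}\cW_c$. By (i), $p_J$ is positive and sub-multiplicative. Hence
\[
e(J):=\lim_{n\to\infty}\frac{\log p_J(n)}{n}=\inf_{n\ge1}\frac{\log p_J(n)}{n}\in[0,\log k].
\]
Fix $\gamma>0$ with $e^\gamma\theta<1$, and put $M_n=\lfloor e^{\gamma n}\rfloor$. For large $n$, the arc $J$ contains $M_n$ arcs of positive length whose mutual distances exceed $C\theta^n$. By (ii), no two of these arcs share a word of length $n$. So one of them, say $J'$, satisfies $p_{J'}(n)\le p_J(n)/M_n$. If $n$ is large enough, then
\[
e(J')\le\frac{\log p_J(n)-\log M_n}{n}\le e(J)-\frac\gamma2 .
\]
The number $\gamma$ does not depend on $J$. Repeating this step, we reach an arc with $e<0$, which is impossible.
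\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
The second assertion follows from the first and Theorem~\ref{thm:typical}~(ii). Let $\bA\in\fD\cap\fI$ be locked, normalized so that $\hrho(\bA)=1$, and put $\alpha=\alpha(\bA)$. By Lemma~\ref{lem:subgradient}, it is enough to show that every maximizing measure of every tuple near $\bA$ has frequency vector $\alpha$.

Suppose instead that $\bA^j\to\bA$ and that $\bA^j$ has a maximizing measure $\mu_j$ with $f(\mu_j)\ne\alpha$. We may normalize $\hrho(\bA^j)=1$. Almost every ergodic component of a maximizing measure is maximizing, so we may also take $\mu_j$ ergodic. By Theorem~\ref{thm:main}~(i), $q\alpha\in\bZ^k$ for some $q\in\bN$. Along a subsequence, one of the vectors $\vp=\pm q(e_i-\alpha_i(1,\dots,1))$ satisfies
\[
\vp\in\bZ^k,\qquad\ip{\vp}{\alpha}=0,\qquad\ip{\vp}{f(\mu_j)}>0\quad\text{for all }j.
\]
Since $\bA$ is locked, we can fix $\eta>0$ with $\hrho(\bA(\eta\vp))=1$.

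By Lemma~\ref{lem:extremal}, $\bA(\eta\vp)$ has an extremal norm $|\cdot|'$, and for large $j$ the tuples $\bA^j$ have extremal norms $|\cdot|_j$ that are uniformly equivalent to $\|\cdot\|$. By the Arzel\`a--Ascoli theorem, we may assume that $|\cdot|_j$ converges to a norm $|\cdot|$ uniformly on compact sets. Define
\[
h(v)=\frac1\eta\log\frac{|v|'}{|v|},\qquad v\ne0.
\]
This function is bounded and invariant under multiplication by non-zero scalars. It is Lipschitz on each set $\{\|v\|\ge b\}$ with $b>0$.

For $c\in\bR/\bZ$, let $\cW_c$ be the set of words $i_1\cdots i_n$ for which there are vectors $u_0,\dots,u_n$ with
\[
u_l=A_{i_l}u_{l-1}\ \ (1\le l\le n),\qquad|u_l|=1\ \text{ and }\ h(u_l)\equiv c\pmod 1\ \ (0\le l\le n).
\]
Each $\cW_c$ is closed under taking factors.

\begin{clm}
Each $\cW_c$ contains words of every length.
\end{clm}

\begin{proof}[Proof of Claim]
Fix $j$. By the ergodic theorem, there is $\omega\in\supp\mu_j$ for which the integers $S_n=\vp_{\omega_1}+\dots+\vp_{\omega_n}$ tend to $+\infty$. By Lemma~\ref{lem:calibrated}, there are vectors $v_n=[\omega|_n]_{\bA^j}v_0$ with $|v_n|_j=1$ for all $n\ge0$. Put $H_n=S_n+h(v_n)$. Since $h$ is bounded, $H_n\to+\infty$. With $i=\omega_{n+1}$,
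\[
\eta(H_{n+1}-H_n)=\log\frac{|e^{\eta\vp_i}A^j_iv_n|'}{|v_n|'}-\log\frac{|v_{n+1}|}{|v_n|}.
\]
As $j\to\infty$, the first ratio is at most $1+o(1)$, because $|\cdot|'$ is extremal for $\bA(\eta\vp)$ and $\bA^j\to\bA$. The second ratio is $1+o(1)$, because $|v_n|_j=|v_{n+1}|_j=1$. Both estimates are uniform in $n$. Thus there are $\ve_j\to0$ such that
\[
H_{n+1}\le H_n+\ve_j,\qquad\forall n\ge0.
\]
Choose a real representative $\tilde c\ge H_0$ of $c$, and let $m$ be the last index with $H_m\le\tilde c$. Then
\[
\tilde c<H_{m+l}\le\tilde c+l\ve_j,\qquad\forall l\ge1.
\]
Since $S_{m+l}$ is an integer, $h(v_{m+l})$ is within $l\ve_j$ of $c$ in $\bR/\bZ$.

Now fix a length $n$ and let $j$ vary. Along a subsequence, the word $\omega_{m+2}\cdots\omega_{m+n+1}$ is constant and the vectors $v_{m+1},\dots,v_{m+n+1}$ converge. Their limits show that this word belongs to $\cW_c$.
\end{proof}

Since $\bA\in\fD$, there is $\theta\in(0,1)$ such that $\|\wedge^2[w]_\bA\|=O(\theta^{|w|})$. Let $w\in\cW_c\cap\cW_{c'}$ have length $n$, with associated vectors $u_l$ and $u'_l$. The Euclidean norms of these vectors are bounded above and away from zero by constants independent of $w,c,c'$. Hence
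\[
\|u_n\wedge u_n'\|=\|(\wedge^2[w]_\bA)(u_0\wedge u'_0)\|=O(\theta^n).
\]
So $u_n'$ is within $O(\theta^n)$ of a scalar multiple of $u_n$, and therefore $|h(u_n)-h(u_n')|=O(\theta^n)$. This gives $\operatorname{dist}(c,c')=O(\theta^n)$. Together with the Claim, it contradicts Lemma~\ref{lem:entropy}.
\end{proof}

\section{Further discussions}\label{se:FD}

For the balanced pairs of \cite{Gao25}, the optimal sequences are balanced words. A weaker form of this property holds for every locked irreducible tuple. By Theorem~\ref{thm:typical}, it therefore holds almost everywhere and on an open dense set, in every dimension.

\begin{prop}\label{prop:balanced}
Let $\bA\in\fI$ be locked, and put $\alpha=\alpha(\bA)$. There is $C>0$ such that every maximizing measure $\mu$ satisfies
\[
\big||w|_i-\alpha_in\big|\le C\qquad\text{for all } i,\ n\ge1 \text{ and } w=\omega|_n \text{ with }\omega\in\supp\mu.
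\]
Unless $\mu$ is the Dirac mass at a fixed point, it is not ergodic for some power of $\sigma$, and in particular it is not weakly mixing.
\end{prop}

\begin{proof}
Normalize $\hrho(\bA)=1$. For small $\eta>0$ we have $P_\bA(\pm\eta e_i)=\pm\eta\alpha_i$. Extremal norms for $\bA(\pm\eta e_i)$ give a constant $C_1$ with
\[
e^{\pm\eta|w|_i}\|[w]_\bA\|\le C_1e^{\pm\eta\alpha_i|w|}
\]
for all words $w$. For the words in the statement, $\|[w]_\bA\|$ is bounded away from zero by Lemma~\ref{lem:calibrated}. This proves the inequality.

If $\mu$ is not the Dirac mass at a fixed point, choose $i$ with $0<\alpha_i<1$. The function
\[
g(\omega)=\limsup_{n\to\infty}\big(\#\{l\le n:\omega_l=i\}-\alpha_in\big)
\]
is bounded on $\supp\mu$, and $g\circ\sigma\equiv g+\alpha_i\pmod1$ there. Thus $g$ modulo $1$ is not almost everywhere constant. It is invariant under $\sigma^q$ whenever $q\alpha_i\in\bZ$.
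\end{proof}

The Thue--Morse sequence shows that this conclusion alone does not imply periodicity. We next describe a class of tuples in which locking does imply it. Let $K$ be the closed positive quadrant, regarded as an interval in the real projective line. A tuple of invertible positive $2\times2$ matrices is {\bf separated} if the intervals $A_iK$ are pairwise disjoint and the intervals $A_i^{\mathsf T}K$ are pairwise disjoint. This is a case of the non-overlapping condition of Bochi and Rams \cite{BR16}. The number of matrices and the signs of their determinants are arbitrary.

\begin{prop}\label{prop:separated}
For a separated tuple $\bA$, every ergodic maximizing measure with a rational frequency vector is periodic. Consequently, $\bA(t)$ has a spectrum maximizing product for all $t$ outside a closed subset of $\bR^k$ of Hausdorff dimension at most $k-1$.
\end{prop}

We close with three remarks on the scope of the results.

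\begin{rmk}[Sharpness]
For a balanced pair $(A,B)$, the maximizing measure of $(A,e^sB)$ has irrational frequencies for uncountably many $s$ \cite[\S~5]{Gao25}. So the set in Theorem~\ref{thm:main}~(iii) can be uncountable. For the tuple $(A,B,0,\dots,0)$, the weights with irrational frequencies contain a hyperplane, so Theorem~\ref{thm:main}~(ii) is sharp for every $k$. The balanced pairs contain a non-empty open subset of $M_2(\bR)^2$ that is a union of curves $s\mapsto(A,e^sB)$. Projecting along these curves shows that the bound $N-1=7$ in Theorem~\ref{thm:typical}~(i) is attained.
\end{rmk}

\begin{rmk}[The role of $\fD$]
Consider the irreducible triple
\[
A_1=\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad
A_2=\begin{pmatrix}0&2\\0&0\end{pmatrix},\qquad
A_3=\begin{pmatrix}0&0\\1/8&0\end{pmatrix}.
\]
After a diagonal conjugation, $A_2$ and $A_3$ both have norm $1/2$. So the triple is locked, with $\alpha=(1,0,0)$. Replace $A_1$ by the rotation $R$ through the angle $\pi/(2n)$. Then $\rho(A_2R^n)=2$ while $\rho(R)=1$, so $(1,0,0)$ is no longer an optimal frequency vector. Hence the triple is not stably locked.
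\end{rmk}

\begin{rmk}[Weighting by determinants]
Suppose that the determinants of the $A_i$ are non-zero algebraic numbers. Baker's theorem \cite[Theorem~3.1]{Bak75} says that $\vp=(\log|\det A_i|)_i$ is Diophantine. By Proposition~\ref{prop:line}, the function
\[
s\mapsto\max_{\mu\in\cM}\Big(\chi(\bA,\mu)+s\int\log|\det A_{\omega_1}|\dif\mu\Big)
\]
is locally affine outside a closed set of Hausdorff dimension zero. For $d=2$, this is the support function of the joint spectrum of Breuillard and Sert \cite{BS21} in the directions $(1+s,s)$. Thus all these directions, apart from a set of dimension zero, expose corners of the joint spectrum.
\end{rmk}

\appendix

\section{Proof of Proposition~\ref{prop:separated}}\label{se:app}

The second assertion follows from the first and Theorem~\ref{thm:main}, since weights preserve separation. For the first, we use a monotonicity property of the kind found in \cite{BR16}.

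\begin{proof}[Proof of Proposition~\ref{prop:separated}]
A common eigenvector of two positive $2\times2$ matrices gives a common Perron direction, either for the matrices or for their transposes. Separation excludes both, so $\bA\in\fI$ by Burnside's theorem. Normalize $\hrho(\bA)=1$, and fix an extremal norm $|\cdot|$ with dual norm $|\cdot|_*$.

Let $\mu$ be an ergodic maximizing measure with $f(\mu)=\alpha\in\frac1q\bZ^k$, and extend it to two-sided sequences. Positive matrices contract $K$, so we can define points $\xi(\omega),\zeta(\omega)\in K$ by
\[
\{\xi(\omega)\}=\bigcap_{n\ge1}A_{\omega_0}\cdots A_{\omega_{1-n}}K,\qquad
\{\zeta(\omega)\}=\bigcap_{n\ge1}A^{\mathsf T}_{\omega_1}\cdots A^{\mathsf T}_{\omega_n}K.
\]
By separation, $\xi$ determines $(\omega_n)_{n\le0}$ and $\zeta$ determines $(\omega_n)_{n\ge1}$. Order $K$ by slope.

\begin{clm}
For $\omega,\omega'\in\supp\mu$, the inequality $\xi(\omega)<\xi(\omega')$ implies $\zeta(\omega)\le\zeta(\omega')$.
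\end{clm}

\begin{proof}[Proof of Claim]
Put $X_n=A_{\omega_0}\cdots A_{\omega_{1-n}}$ and $Y_n=A_{\omega_n}\cdots A_{\omega_1}$. By Lemma~\ref{lem:calibrated}, there are $x_n,y_n$ with $|x_n|=|y_n|_*=1$ and $\ip{Y_n^{\mathsf T}y_n}{X_nx_n}=1$. Along a subsequence, $X_nx_n\to v$ and $Y_n^{\mathsf T}y_n\to u$, where
\[
|v|\le1,\qquad|u|_*\le1,\qquad\ip{u}{v}=1.
\]
The matrices $X_n$ are bounded, and the directions of both of their columns tend to $\xi(\omega)$. So $v$ spans $\xi(\omega)$. Likewise $u$ spans $\zeta(\omega)$. After a common change of sign, $u$ and $v$ are positive. Let $u',v'$ be the corresponding vectors for $\omega'$. Then
\[
\det(u,u')\det(v,v')=1-\ip{u}{v'}\ip{u'}{v}\ge0,
\]
which proves the claim.
\end{proof}

Suppose that $\mu$ is not periodic. Then the distributions of the past and of the future have no atoms, and hence neither do those of $\xi$ and $\zeta$. By the Claim,
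\[
z(\omega):=\mu\{\xi<\xi(\omega)\}=\mu\{\zeta<\zeta(\omega)\},\qquad\omega\in\supp\mu,
\]
and $z$ is uniformly distributed on $[0,1]$.

Since $\zeta(\omega)\in A_{\omega_1}^{\mathsf T}K$, there is a partition of $[0,1]$ into intervals $I_i$ of length $\alpha_i$ such that almost surely $\omega_1=i$ iff $z(\omega)\in I_i$. Since $\xi(\omega)\in A_{\omega_0}K$, there is a similar partition into intervals $J_i$ of length $\alpha_i$ for the events $\omega_0=i$.

The shift carries $\{\omega_1=i\}$ onto $\{\omega_0=i\}$ and preserves $\mu$. It acts on $\xi$ by the projective map of $A_i$, which is monotone. Hence, almost surely on $\{\omega_1=i\}$,
\[
z(\sigma\omega)-\inf J_i=
\begin{cases}
z(\omega)-\inf I_i&\text{if }\det A_i>0,\\
\sup I_i-z(\omega)&\text{if }\det A_i<0.
\end{cases}
\]
So $z\circ\sigma=T\circ z$ almost surely, where $T$ maps each $I_i$ isometrically onto $J_i$. All endpoints lie in $\frac1q\bZ$, so $T$ permutes the intervals $(\frac lq,\frac{l+1}q)$ isometrically. Therefore some power $T^m$ is the identity almost everywhere. Since $z$ determines $\omega_1$, we get $\omega_{n+m}=\omega_n$ almost surely for every $n$. Thus $\mu$ is periodic, a contradiction.
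\end{proof}

\end{document}
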